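\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{On the singularity of generic self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for self-similar measures on the line generated by $k\ge3$
orientation-preserving similarities, the dimension is less than one on a dense
subset of the entire parameter space. Consequently, the topologically generic
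such measure is singular, however close its contraction ratios are to one.
Explicit singular examples with rational contraction ratios near one are
given as well.
\end{abstract}

\maketitle

\section{Introduction}

A self-similar measure is either absolutely continuous or singular, and when
its pieces overlap heavily one expects the former. This expectation is known
to be correct for almost all parameters. In this paper we show that it fails
everywhere in the sense of Baire category, as soon as there are three or more
similarities. In particular, no open set of parameters consists of absolutely
continuous measures, or even of measures of dimension one.

Denote by $\Delta_k$ the set of probability vectors with $k$ positive entries.
For $\lambda\in(0,1)^k$, $t\in\R^k$ and $p\in\Delta_k$, let
$g_i(x)=\lambda_ix+t_i$ and let $\nu=\nu_{\lambda,t,p}$ be the unique
probability measure on $\R$ with
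\begin{equation}\label{eq:stationarity}
 \nu=\sum_{i=1}^kp_i(g_i)_*\nu .
\end{equation}
Write $H(p)=-\sum_ip_i\log p_i$ and $\chi=-\sum_ip_i\log\lambda_i$. The ratio
$H(p)/\chi$ is the similarity dimension, and it is a standard upper bound for
the Hausdorff dimension $\dim\nu$. The parameters are called supercritical if
$H(p)>\chi$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $k\ge3$. The set of $(\lambda,t,p)$ with $\dim\nu_{\lambda,t,p}<1$ is dense
in $(0,1)^k\times\R^k\times\Delta_k$. The set of $(\lambda,t,p)$ for which
$\nu_{\lambda,t,p}$ is singular is a dense $G_\delta$ set.
\end{theorem}

Generic parameters have no exact overlaps, so by the recent solution of the
exact overlaps conjecture \cite{KK26a,OAI26a} they satisfy
$\dim\nu=\min\{1,H(p)/\chi\}$. The generic supercritical self-similar measure
is therefore singular and of dimension one.

We recall what is known in the direction of absolute continuity. Solomyak
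\cite{Sol95} proved that the Bernoulli convolution with parameter
$\lambda\in(1/2,1)$ is absolutely continuous for almost every $\lambda$, and
Shmerkin \cite{Shm14} showed that the exceptions have Hausdorff dimension zero.
Varj\'u \cite{Var19} obtained absolute continuity for all algebraic $\lambda$
that are close to one in terms of their Mahler measure. Kittle and Kogler
extended this to inhomogeneous self-similar measures \cite{KK25}. In
\cite{KK26b} they showed that the density of an absolutely continuous
self-similar measure always lies in $L^q$ for some $q>1$, and they obtained
continuous densities for algebraic Bernoulli convolutions with $\lambda$ close
to one in terms of its degree and Mahler measure. These results lead to the
question of whether the arithmetic conditions are needed at all, that is,
whether contraction ratios sufficiently close to one force absolute continuity.
For Bernoulli convolutions this is a well-known open problem, see
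\cite{PSS00}. Theorem~\ref{thm:main} gives a negative answer for inhomogeneous
self-similar measures.

Saglietti--Shmerkin--Solomyak \cite{SSS18} proved that for fixed $p$ and fixed
distinct translations, $\nu_{\lambda,t,p}$ is absolutely continuous for almost
every supercritical $\lambda$. Solomyak \cite{Sol21} established power decay of
the Fourier transform $\widehat\nu(\xi)=\int e^{2\pi i\xi x}\,d\nu(x)$ outside a
set of $\lambda$ of Hausdorff dimension zero. We deduce
Theorem~\ref{thm:main} from the following more precise statement, by which the
exceptional sets in both results are residual.

\begin{theorem}\label{thm:fixed}
Let $k\ge3$. For Lebesgue almost every $p\in\Delta_k$ and every $t\in\Q^k$,
there is a dense set of rational $\lambda\in(0,1)^k$ with
$\dim\nu_{\lambda,t,p}<1$. Moreover, for a dense $G_\delta$ set of
$\lambda\in(0,1)^k$ the measure $\nu=\nu_{\lambda,t,p}$ is singular and
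satisfies
\begin{equation}\label{eq:slow}
 \sup_{\xi\ge2}|\widehat\nu(\xi)|\log\xi=\infty .
\end{equation}
\end{theorem}

The singular supercritical examples known to us lie in thin parts of the
parameter space. Erd\H{o}s \cite{Erd39} showed that the Bernoulli convolution
is singular when $1/\lambda$ is a Pisot number, and Garsia \cite{Gar63} deduced
the entropy gap that makes its dimension less than one. The first non-Pisot
examples, among them the quartic Salem numbers in $(1,2)$, were found recently
\cite{OAI26b,CFMZ26}. Neunh\"auserer \cite{Neu06} constructed inhomogeneous
examples. Closest to Theorem~\ref{thm:main} is the work of Simon--V\'ag\'o
\cite{SV19}, who found a dense $G_\delta$ set of singular measures in a
one-parameter family with fixed contraction ratio $1/3$; see also \cite{NPS12}
for convolutions of Cantor measures. Since Pisot numbers form a closed
countable set, Erd\H{o}s's argument cannot produce a dense set of contraction
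ratios.

Our starting point is that the Pisot property is only needed on average.
Suppose that $\lambda_i=2^{-a_i}3^{-b_i}$, where $a_i$ and $b_i$ are integers of
either sign. We call $p\in\Delta_k$ \emph{resonant} for $\lambda$ if
\begin{equation}\label{eq:resonant}
 \sum_ip_ia_i>0\quad\text{ and }\quad\sum_ip_ib_i>0 .
\end{equation}
A long random product of the $1/\lambda_i$ is then an integer with high
probability, although its factors need not be. These $2$-adic and $3$-adic
drifts also govern the Poisson boundary of the random walk, by work of
Brofferio \cite{Bro06}. Unlike the Pisot property, \eqref{eq:resonant} holds
for a dense set of pairs $(\lambda,p)$. Under a positivity assumption it
directly implies a drop in dimension.

\begin{theorem}\label{thm:explicit}
Let $\lambda_i=2^{-a_i}3^{-b_i}\in(0,1)$ for $1\le i\le k$ and let $p$ be
resonant. Let $\sigma$ be a finitely supported probability measure on $\Z$ whose
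Fourier transform is positive everywhere. Then the self-similar measure of the
maps $x\mapsto\lambda_ix+d$ with weights $p_i\sigma(d)$ has dimension less than
one.
\end{theorem}

\begin{corollary}\label{cor:explicit}
Let $\lambda_1=3^5/2^8=0.949\ldots$, $\lambda_2=2^{19}/3^{12}=0.986\ldots$,
$p=(\frac{31}{44},\frac{13}{44})$ and
$\sigma=\frac16\delta_{-1}+\frac23\delta_0+\frac16\delta_1$. The resulting
self-similar measure has similarity dimension greater than $36$ and Hausdorff
dimension less than one.
\end{corollary}

\begin{proof}
Both sums in \eqref{eq:resonant} equal $1/44$. Thus $\chi=(\log6)/44<0.0408$,
while the entropy of the weights exceeds $1.47$.
\end{proof}

We comment on the proofs. The Fourier transform of a non-atomic self-similar
measure with two multiplicatively independent contraction ratios tends to zero
\cite{LS22}, so no single sequence of frequencies detects singularity as it
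does for Erd\H{o}s. The decay can be logarithmically slow, see \cite{BB26} and
the work of Paukkonen--Sahlsten--Streck reported there. We use all the
frequencies $2^a3^b$ together. By the $L^q$ theorem of \cite{KK26b} and an
inequality of Gundy--Varopoulos \cite{GV76}, the numbers $\widehat\nu(2^a3^b)$
with $a,b\ge0$ are square summable whenever $\nu$ is absolutely continuous. For
integer translations they also solve a discrete heat equation in one space
dimension, and a solution that carries a non-zero amount of heat is not square
summable. This resembles the absence of weak disorder for directed polymers in
dimension $1+1$ \cite{CH02,CSY03}.

The main difficulty is to show that the amount of heat, which we call the flux,
does not vanish when there is no positivity. We do this by deforming $p$ into a
resonant vector for which $\nu$ has an obvious singularity, and by proving a
unique continuation property for the flux along the deformation. The latter
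rests on Ridout's theorem. There is room for such a deformation only if
$k\ge3$. We obtain no result for generic systems of two maps, for Bernoulli
convolutions, or for generic $\lambda$ with a prescribed $p$ such as the
uniform vector.

\subsection*{Machine Contribution Statement}
This paper was produced by an AI system. Its proofs have not been formally
verified.

\section{Proof of Theorem~\ref{thm:explicit}}\label{sec:criterion}

Write $e(x)=e^{2\pi ix}$. For $u=(a,b)$ we denote
\[
 [u]=2^a3^b,\qquad \ell(u)=a\log2+b\log3\quad\text{ and }\quad
 |u|=\max\{|a|,|b|\},
\]
and we let $Q=\Z_{\ge0}^2$. In this section we assume that $t\in\Z^k$, that
$\lambda_i=[v_i]^{-1}$ with $v_i\in\Z^2$ not necessarily distinct, and that $p$
is resonant. Thus $\ell(v_i)>0$ for all $i$, both coordinates of
$\bar v=\sum_ip_iv_i$ are positive, and $\ell(\bar v)=\chi$. Constants $c,C>0$
may depend on these data and may change from line to line.

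Let $i_1,i_2,\ldots$ be independent samples from $p$ and put
$S_n=v_{i_1}+\cdots+v_{i_n}$. Then $\nu$ is the law of
$X=\sum_{n\ge0}t_{i_{n+1}}[S_n]^{-1}$. For $u\in\Z^2$, let $\nu^u$ be the law of
$[u]X$ modulo one, whose $m$-th Fourier coefficient is $\widehat\nu(m[u])$. If
$u\in Q$, then $[u]t_i$ is an integer, so \eqref{eq:stationarity} gives
\begin{equation}\label{eq:harmonic}
 \nu^u=\sum_ip_i\nu^{u-v_i}\qquad\text{for }u\in Q .
\end{equation}
The relevant frequencies come from the tube
\[
 T_N=\{u\in Q:\ \ell(u)\le N\text{ and }\dist(u,\R\bar v)\le N^{2/3}\},
\]
which has $O(N^{2/3})$ points in each strip $j\le\ell(u)<j+1$. The last step in
the proof of the next lemma follows Garsia \cite{Gar63}.

\begin{lemma}[Criterion for dimension drop]\label{lem:criterion}
Suppose that for some integer $m\ge1$,
\begin{equation}\label{eq:criterion}
 \liminf_{N\to\infty}\frac1N\sum_{u\in T_N}|\widehat\nu(m[u])|>0 .
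\end{equation}
Then $\dim\nu<1$ and \eqref{eq:slow} holds.
\end{lemma}

\begin{proof}
If \eqref{eq:slow} failed, the sum in \eqref{eq:criterion} would be
$O(N^{2/3}\log N)$. It remains to bound the dimension.

Let $N$ be large. As $|T_N|=O(N^{5/3})$, there are complex numbers $c_u$ of
modulus one such that
\[
 f(x)=|T_N|^{-1/2}\operatorname{Re}\sum_{u\in T_N}c_ue(m[u]x)
 \quad\text{ satisfies }\quad\int f\,d\nu\ge cN^{1/6}.
\]
We show that $f$ is small with respect to Lebesgue measure, as in \cite{GV76}.
On $\R/\Z$, conditional expectation onto the $2^{-j}$-periodic sets retains
exactly the frequencies divisible by $2^j$. Hence, grouping the terms of $f$ by
the first coordinate of $u$, in decreasing order, gives a martingale difference
sequence. In the same way each group splits into martingale differences
according to the second coordinate. Real martingale differences satisfy
$\|\sum_jd_j\|_q^2\le(q-1)\sum_j\|d_j\|_q^2$ for $q\ge2$, see \cite{Rio09}.
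Applying this twice gives $\|f\|_{L^q[0,1]}\le q$ for all integers $q\ge1$, and
therefore
\[
 \int_0^1\exp(f/6)\,dx\le1+\sum_{q\ge1}\frac{q^q}{6^qq!}\le2 .
\]

Let $M=\lceil e^{2N}\rceil$ and $Y=\lfloor MX\rfloor/M$. The function $f$ varies
by at most one on intervals of length $1/M$, and $X$ is bounded. By Jensen's
inequality, the Shannon entropy of $Y$ satisfies
\begin{equation}\label{eq:deficit}
 H(Y)\le\log\sum_y\exp(f(y)/6)-\E[f(Y)/6]\le\log M-cN^{1/6}+C,
\end{equation}
where the sum is over the values of $Y$.

Now let $n=\lceil4N/\chi\rceil$ and consider the random map
$\gamma_n=g_{i_1}\circ\cdots\circ g_{i_n}$, which we write as
$x\mapsto[S_n]^{-1}x+X_n$. Let $U_n$ be the coordinatewise maximum of
$S_0,\ldots,S_n$. Then $[U_n]X_n$ is an integer. Each coordinate of $U_n-S_n$ is
distributed as the maximum of the first $n$ positions and the starting point of
a random walk with bounded steps and negative drift, so $\E|U_n-S_n|\le C$.

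The pair $(S_n,U_n)$ takes $O(n^4)$ values. Given this pair and $Y$, the number
$X_n$ lies in an interval of length $1/M+C[S_n]^{-1}$, so it takes at most
$C[U_n-S_n]\max\{1,[S_n]/M\}$ values. Thus
\[
 H(\gamma_n)\le H(Y)+\E\bigl[\max\{0,\ell(S_n)-\log M\}\bigr]+C\log N .
\]
By Chebyshev's inequality $\Prob(\ell(S_n)<\log M)=O(1/N)$, so the expectation
is $\chi n-\log M+O(1)$. Together with \eqref{eq:deficit} this gives
\[
 H(\gamma_n)\le\chi n-cN^{1/6}+C\log N<\chi n
\]
for large $N$. The measure $\nu$ is also the self-similar measure of the law of
$\gamma_n$, whose similarity dimension is $H(\gamma_n)/(\chi n)$. Hence
$\dim\nu<1$.
\end{proof}

Since $p$ is resonant, we can fix $u_*\in Q$ such that the walk $u_*+S_n$ stays
in $Q$ forever with probability at least $1/2$. Let $G(u)$ be the probability
that this walk visits $u$ before it first leaves $Q$. As $\ell$ increases along
the walk, no point is visited twice.

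\begin{lemma}[Domination]\label{lem:domination}
Let $F$ be a function on $\Z^2$, with values in $[0,\infty)$ or in the positive
measures on $\R/\Z$, such that $F(u)=\sum_ip_iF(u-v_i)$ for $u\in Q$. Then
$F(u)\ge G(u)F(u_*)$ for all $u$.
\end{lemma}

\begin{proof}
We have $G=0$ outside $Q$, $G(u_*)=1$, and $G(u)=\sum_ip_iG(u-v_i)$ for all other
$u\in Q$. The claim follows by induction over $u\in Q$ in order of increasing
$\ell(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Here $\widehat\nu(\xi)=\widehat\sigma(\xi)\sum_ip_i\widehat\nu(\lambda_i\xi)$. As
$\sigma$ is symmetric, $\widehat\nu$ is real. It is positive near zero, and
therefore positive everywhere. By \eqref{eq:harmonic} and
Lemma~\ref{lem:domination}, $\widehat\nu([u])\ge G(u)\widehat\nu([u_*])$. For
small $c$ and large $N$, Hoeffding's inequality shows that with probability at
least $1/4$ the walk $u_*+S_n$ spends its first $cN$ steps in $T_N$. Thus
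$\sum_{u\in T_N}G(u)\ge cN/4$, and Lemma~\ref{lem:criterion} applies with $m=1$.
\end{proof}

\section{Generic parameters: Proof of Theorems~\ref{thm:main}
and~\ref{thm:fixed}}

Both theorems follow from the next proposition, in which the maps are fixed and
the weights vary.

\begin{proposition}[Dimension drop for almost all resonant weights]
\label{prop:weights}
Let $t\in\Q^k$ and let $\lambda_i=[v_i]^{-1}\in(0,1)$ with $v_i\in\Z^2$. Assume
that
\begin{enumerate}
\item[(i)] the points $v_i$ do not lie on an affine line,
\item[(ii)] the maps $g_i$ have no common fixed point,
\item[(iii)] there is a resonant $p'\in\Delta_k$ with
$p'_i\ge\lambda_i^{1/10}$ for some $i$.
\end{enumerate}
Then for Lebesgue almost every resonant $p\in\Delta_k$, the measure
$\nu_{\lambda,t,p}$ has dimension less than one and satisfies \eqref{eq:slow}.
\end{proposition}

The theorems are deduced in Section~\ref{sec:deduction}. In
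Section~\ref{sec:flux} we reduce Proposition~\ref{prop:weights} to the
non-vanishing of the flux, which is shown in Section~\ref{sec:nonvanishing}.
Both steps use a decay estimate for $\widehat\nu$ along the boundary of $Q$,
whose proof occupies Section~\ref{sec:decay}.

\subsection{Deduction of Theorems~\ref{thm:main} and~\ref{thm:fixed}}
\label{sec:deduction}

\begin{lemma}[Density of resonances]\label{lem:density}
Let $k\ge3$. For all but countably many $p\in\Delta_k$ there is a dense set of
$\lambda\in(0,1)^k$ of the form $\lambda_i=[v_i]^{-1}$ for which $p$ is resonant
and \textup{(i)} and \textup{(iii)} hold.
\end{lemma}

\begin{proof}
Let $\Gamma=(\log2)^{-1}\Z^k+(\log3)^{-1}\Z^k$. We assume that
$\R p\cap\Gamma=\{0\}$, which excludes countably many $p$. Fix
$\lambda^0\in(0,1)^k$ and let $L=(-\log\lambda_i^0)_{i\le k}$. The vector $p$ and
the non-zero elements of $\Gamma$ span countably many planes. Since $k\ge3$, we
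can choose $p'\in\Delta_k$ outside these planes with
$p_1'>(\lambda^0_1)^{1/10}$. Then $xp+yp'\in\Gamma$ only if $x=y=0$.

Consider the homomorphism $\Phi:\Z^k\times\Z^k\to\R^k\times\R\times\R$ given by
\[
 \Phi(a,b)=\bigl(a\log2+b\log3,\ \langle a,p\rangle\log2,\
 \langle a,p'\rangle\log2\bigr).
\]
If $(\xi,x,y)$ has integer inner product with every value of $\Phi$, then
$\xi\log3$ and $(\xi+xp+yp')\log2$ lie in $\Z^k$. Hence $xp+yp'\in\Gamma$, so
$x=y=0$, and then $\xi=0$ as $\log2/\log3$ is irrational. By Kronecker's
theorem $\Phi$ has dense image, and so does its restriction to any coset of
$2\Z^k\times2\Z^k$.

We may therefore choose $v_i=(a_i,b_i)$ such that $v_1,v_2,v_3$ are congruent
modulo two to $(0,0),(1,0),(0,1)$ and $\Phi(a,b)$ is as close as we like to
$(L,\langle L,p\rangle/2,\langle L,p'\rangle/2)$. The congruences give (i), and
$\lambda$ is close to $\lambda^0$. Both $\langle a,p\rangle\log2$ and
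$\langle b,p\rangle\log3$ are close to $\langle L,p\rangle/2>0$, so $p$ is
resonant. The same applies to $p'$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fixed}]
There are countably many pairs $(\lambda,t)$ as in
Proposition~\ref{prop:weights}. Let $p$ lie outside all the associated null
sets and outside the countable set from Lemma~\ref{lem:density}, and let
$t\in\Q^k$. If $t=0$, then $\nu=\delta_0$ and there is nothing to prove.
Otherwise (ii) holds for an open dense set of $\lambda$, since the fixed points
are $t_i/(1-\lambda_i)$. Hence $\dim\nu<1$ and \eqref{eq:slow} hold for a dense
set of rational $\lambda$. As such pairs $(t,p)$ are dense, the first claim of
Theorem~\ref{thm:main} follows as well.

We conclude with a standard argument, see \cite{PSS00,SV19}. The measure $\nu$
is singular if and only if for every $n$ there is a continuous compactly
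supported $f:\R\to[0,1]$ with $\int f\,dx<1/n$ and $\int f\,d\nu>1-1/n$. Since
$\nu$ depends weakly continuously on the parameters, singularity is a $G_\delta$
condition, and so is \eqref{eq:slow}. As measures of dimension less than one
are singular, the remaining claims follow.
\end{proof}

\subsection{The reduction to the flux}\label{sec:flux}

From now on we fix $\lambda$ and $t$ as in Proposition~\ref{prop:weights} and
write $\nu_p=\nu_{\lambda,t,p}$ and $\lambda_*=\max_i\lambda_i$. By (ii), two of
the maps do not commute. After relabelling the maps and multiplying $t$ by a
positive integer, which only dilates $\nu_p$, we may assume that $t\in\Z^k$ and
that
\[
 \tau=|g_1(g_2(0))-g_2(g_1(0))|
\]
is a positive integer.

We will need complex weights. For $p\in\C^k$ with $\sum_ip_i=1$, let
$\|p\|_1=\sum_i|p_i|$, let $p^+$ be the probability vector
$(|p_i|/\|p\|_1)_{i\le k}$, and define $\gamma(p)\ge0$ by
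$\|p\|_1=\lambda_*^{-\gamma(p)}$. We only consider $p$ with $\gamma(p)\le1/2$. Set
\[
 \widehat\nu_p(\xi)=\lim_{n\to\infty}\sum_{i_1,\ldots,i_n}
 p_{i_1}\cdots p_{i_n}\,e\bigl(\xi\,g_{i_1}\circ\cdots\circ g_{i_n}(0)\bigr).
\]
Consecutive terms differ by $O(|\xi|\lambda_*^{n/2})$. So the limit exists, is
holomorphic in $p$, is uniformly bounded for $|\xi|\le1$, and agrees with the
Fourier transform when $p\in\Delta_k$. It satisfies
\begin{equation}\label{eq:functional}
 \widehat\nu_p(\xi)=\sum_ip_ie(\xi t_i)\widehat\nu_p(\lambda_i\xi),
\end{equation}
and iterating this until all frequencies are at most one gives
\begin{equation}\label{eq:trivial}
 |\widehat\nu_p(\xi)|\le C\max\{1,|\xi|\}^{\gamma(p)}.
\end{equation}

For $m\in\Z$ and $N\ge1$, we define the \emph{flux} through the line $\ell=N$ by
\begin{equation}\label{eq:flux}
 J_N(m,p)=\sum_{u\in Q}\phi_N(u)\widehat\nu_p(m[u]),\qquad
 \phi_N(u)=\sum_ip_i1_{\{\ell(u)\le N<\ell(u+v_i)\}}.
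\end{equation}
This sum has $O(N)$ non-zero terms. Let $D=\max_i|v_i|$ and
\[
 \partial Q=\{(a,b)\in\Z^2:\ |\min\{a,b\}|\le D\}.
\]
If exactly one of $w$ and $w+v_i$ lies in $Q$, then $w\in\partial Q$. On
$\partial Q$ we have $\ell(w)\ge c|w|-C$, and each strip $j\le\ell(w)<j+1$
contains $O(1)$ points of $\partial Q$.

\begin{lemma}[Conservation law]\label{lem:conservation}
We have
\[
 J_N(m,p)=\sum_ip_i\sum_{\substack{w\in\partial Q\\ \ell(w+v_i)\le N}}
 \bigl(1_Q(w+v_i)-1_Q(w)\bigr)\widehat\nu_p(m[w]).
\]
\end{lemma}

\begin{proof}
Let $F(u)=\widehat\nu_p(m[u])$ and $Q_N=\{u\in Q:\ell(u)\le N\}$. By
\eqref{eq:functional}, $F(u)=\sum_ip_iF(u-v_i)$ on $Q$. Summing over $Q_N$ gives
\[
 \sum_ip_i\sum_w\bigl(1_{Q_N}(w)-1_{Q_N}(w+v_i)\bigr)F(w)=0 .
\]
The bracket equals $1_Q(w)-1_Q(w+v_i)$ if $\ell(w+v_i)\le N$, it equals $1_Q(w)$
if $\ell(w)\le N<\ell(w+v_i)$, and it vanishes otherwise.
\end{proof}

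The terms in Lemma~\ref{lem:conservation} are controlled by the following
estimate. It is essential that $c_*$ and $C_*$ do not depend on $A$.

\begin{proposition}[Decay along the boundary]\label{prop:decay}
Let $\mathcal P\subset\Delta_k$ be a compact set of resonant vectors. There are
$c_*\in(0,1)$ and $C_*\ge1$ with the following property. For every $A\ge1$ and
every sufficiently large integer $R$ there is a set
$\mathcal B_R\subset\{1,\ldots,R\}$ of at most $R^{1/2}$ elements such that for
all $w\in\partial Q$ and all integers $1\le m\le R$ the following hold.
\begin{enumerate}
\item[(a)] If $m\notin\mathcal B_R$ and $C_*\log R\le\ell(w)\le R^{1/10}$, then
for all complex weights $p$ with $p^+\in\mathcal P$ and $\gamma(p)\le1/2$,
\[
 |\widehat\nu_p(m[w])|\le C_*(m[w])^{\gamma(p)}
 \exp\bigl(-c_*\min\{\ell(w),A\log R\}\bigr).
\]
\item[(b)] If $\ell(w)\ge R^{1/10}$, then
$|\widehat\nu_p(m[w])|\le\ell(w)^{-A}$ for all $p\in\mathcal P$.
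\end{enumerate}
\end{proposition}

By Lemma~\ref{lem:conservation} and (b), for every $m\ge1$ the limit
\[
 J(m,p)=\lim_{N\to\infty}J_N(m,p)
\]
exists and is continuous on the set of resonant vectors.

\begin{lemma}[Flux gives dimension drop]\label{lem:flux-drop}
If $p$ is resonant and $J(m,p)\ne0$ for some $m\ge1$, then $\dim\nu_p<1$ and
$\nu_p$ satisfies \eqref{eq:slow}.
\end{lemma}

\begin{proof}
Let $N$ be a large integer and let $u\in Q\setminus T_N$ with $\ell(u)\le N$. The
walk $u-S_n$ leaves $Q$ after $O(N)$ steps, at a random point $w\in\partial Q$,
and \eqref{eq:harmonic} gives $\widehat\nu_p(m[u])=\E[\widehat\nu_p(m[w])]$. By
Hoeffding's inequality, outside an event of probability $O(N^{-2})$ the walk
$S_n$ stays within $N^{2/3}/2$ of $\R\bar v$ up to this time. In that case
$|w|\ge cN^{2/3}$, and Proposition~\ref{prop:decay}(b) with $A=3$ applies. Hence
$\widehat\nu_p(m[u])=O(N^{-2})$.

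There are $O(N^2)$ such points $u$. Moreover, $\sum_{j=1}^N\phi_j(u)$ is bounded
and vanishes when $\ell(u)>N$. Thus \eqref{eq:flux} gives
\[
 \sum_{j=1}^N|J_j(m,p)|\le C\sum_{u\in T_N}|\widehat\nu_p(m[u])|+C .
\]
The left-hand side is asymptotic to $N|J(m,p)|$, so Lemma~\ref{lem:criterion}
applies.
\end{proof}

\subsection{Non-vanishing of the flux}\label{sec:nonvanishing}

We first show that the flux is large at the vector $p'$ from (iii).

\begin{lemma}[Flux at $p'$]\label{lem:lower}
For all sufficiently large $N$ and all integers $R\ge1$,
\[
 \sum_{|m|\le R}|J_N(m,p')|\ge cR^{9/10},
\]
with $c>0$ independent of $N$ and $R$.
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec:criterion} for the weights $p'$. The
numbers $J_N(m,p')$ are the Fourier coefficients of the positive measure
$\mu_N=\sum_{u\in Q}\phi_N(u)\nu^u$. For $N\ge\ell(u_*)$, the sum
$\sum_u\phi_N(u)G(u)$ is the probability that all points of the walk $u_*+S_n$
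with $\ell\le N$ lie in $Q$. So \eqref{eq:harmonic} and
Lemma~\ref{lem:domination} give $\mu_N\ge\frac12\nu^{u_*}$.

With $i$ as in (iii), the set $g_i^n(\supp\nu_{p'})$ has diameter
$O(\lambda_i^n)$ and $\nu_{p'}$-measure at least $\lambda_i^{n/10}$. Hence
$\mu_N$ gives mass at least $cR^{-1/10}$ to some arc of length $1/(4R)$. The
Fej\'er kernel of order $R$ centred on this arc is non-negative, is at least
$cR$ on the arc, and has Fourier coefficients of modulus at most one.
Integrating it against $\mu_N$ proves the claim.
\end{proof}

To transport this bound away from $p'$ we use the two-constants theorem
\cite[Section~4.3]{Ran95} in the following form. Let $\Omega\subset\C$ be an open
rectangle containing $[0,1]$, and let $Z\subset[0,1)$ be a compact set of
positive length. Then there is $\omega\in(0,1)$ such that every bounded
holomorphic function $f$ on $\Omega$ satisfies
\begin{equation}\label{eq:two-constants}
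 |f(1)|\le\Bigl(\sup_Z|f|\Bigr)^{\omega}\Bigl(\sup_\Omega|f|\Bigr)^{1-\omega}.
\end{equation}
Here $\omega$ is the harmonic measure of $Z$ in $\Omega\setminus Z$ seen from
$1$. It is positive because sets of positive length are not polar.

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
The resonant vectors form a convex open subset of $\Delta_k$. Let $\mathcal Z$ be
the relatively closed subset on which $J(m,\cdot)$ vanishes for all $m\ge1$. By
Lemma~\ref{lem:flux-drop} it suffices to show that $\mathcal Z$ is a null set.
Assume that it is not. Using polar coordinates around $p'$, we find a resonant
$p''$ and a compact $Z\subset[0,1)$ of positive length such that
\[
 p(z)=(1-z)p''+zp'\in\mathcal Z\qquad\text{for all }z\in Z .
\]

Let $\mathcal P$ be a compact neighbourhood of $p([0,1])$ consisting of resonant
vectors, and let $c_*$ and $C_*$ be given by Proposition~\ref{prop:decay}. Choose
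an open rectangle $\Omega\supset[0,1]$ so small that $p(z)^+\in\mathcal P$ and
$\gamma(p(z))\le c_*/2$ for $z\in\Omega$. Let $\omega$ be as in
\eqref{eq:two-constants}, and only then fix $A\ge2C_*$ with
\[
 \omega(c_*A-1)\ge C_*+2 .
\]
Let $R$ be large and $N=A\log R$. For $m\in\{1,\ldots,R\}\setminus\mathcal B_R$,
consider the holomorphic function $f_m(z)=J_N(m,p(z))$.

We bound $f_m$ on $\Omega$ using Lemma~\ref{lem:conservation}. By
\eqref{eq:trivial}, the $O(\log R)$ terms with $\ell(w)\le C_*\log R$ are each
$O(R^{(1+C_*)/2})$. The other terms have $\ell(w)\le A\log R$, so by
Proposition~\ref{prop:decay}(a) they are $O(R^{1/2}e^{-c_*\ell(w)/2})$. Therefore
\[
 \sup_\Omega|f_m|\le R^{1+C_*}.
\]
For $z\in Z$ we have $J(m,p(z))=0$, so Lemma~\ref{lem:conservation} expresses
$f_m(z)$ as a sum over $w\in\partial Q$ with $\ell(w)\ge N-C$. We apply (a) to the
terms with $\ell(w)\le R^{1/10}$, noting that $\gamma(p(z))=0$. To the rest we
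apply (b) with $10A+1$ in place of $A$. This gives
\[
 \sup_Z|f_m|\le CR^{1/10-c_*A}+CR^{-A}\le R^{1-c_*A}.
\]
By \eqref{eq:two-constants} and the choice of $A$, it follows that
$|J_N(m,p')|=|f_m(1)|\le R^{-1}$.

For $m=0$ and $m\in\mathcal B_R$ we use the bound $|J_N(m,p')|\le CN$, which is
immediate from \eqref{eq:flux}. As $J_N(-m,p')$ is the complex conjugate of
$J_N(m,p')$, we conclude that
\[
 \sum_{|m|\le R}|J_N(m,p')|\le CAR^{1/2}\log R .
\]
For large $R$ this contradicts Lemma~\ref{lem:lower}.
\end{proof}

\subsection{Decay along the boundary from Ridout's theorem}\label{sec:decay}

This subsection is devoted to Proposition~\ref{prop:decay}. We write $\|x\|$ for
the distance from $x\in\R$ to the nearest integer. The arithmetic input is the
following variant of an estimate of Mahler \cite{Mah57}.

\begin{lemma}[Fractional parts]\label{lem:ridout}
For every $\varepsilon>0$ there is $c_\varepsilon>0$ with the following property.
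If $u\in\Z^2$ satisfies $[u]\ge1$ and $q$ is a positive integer with
$q[u]\notin\Z$, then $\|q[u]\|\ge c_\varepsilon q^{-2}e^{-\varepsilon|u|}$.
\end{lemma}

\begin{proof}
Let $\kappa\in(0,1)$. Ridout's theorem \cite{Rid57}, see also
\cite[Section~6.2]{BG06}, applied to rational approximations of $1$, gives
$c>0$ such that all distinct coprime positive integers $x,y$ satisfy
\[
 |x-y|\cdot|xy|_2|xy|_3\ge c\max\{x,y\}^{-1-\kappa}.
\]
Here $|\cdot|_2$ and $|\cdot|_3$ are the $2$-adic and $3$-adic absolute values.
Coprimality can be dropped, since $g|g|_2|g|_3\ge1$ for a common factor $g$.

Write $[u]=P/P'$ in lowest terms, let $r\ge1$ be an integer nearest to $q[u]$,
and take $x=qP$ and $y=rP'\le2x$. Then $|x-y|=P'\|q[u]\|$ and
$|xy|_2|xy|_3\le(PP')^{-1}$. Hence
$\|q[u]\|\ge c(2q)^{-1-\kappa}P^{-\kappa}$. As $P\le6^{|u|}$, the claim follows by
taking $\kappa$ small.
\end{proof}

Fix a positive integer $H$ such that all the numbers $H\lambda_i\lambda_{i'}$ are
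integers, and let $\rho=\lambda_*^2$. A \emph{chain} is a sequence of positive
reals $y_0,y_1,\ldots$ all of whose ratios $\rho_j=y_{j+1}/y_j$ have the form
$\lambda_i\lambda_{i'}$. We call the index $j$ \emph{loud} if
$\|y_j\|\ge1/(4H)$ and \emph{quiet} otherwise. Let $n(R)$ be the least integer
with $\rho^{n(R)}\le1/R$. The next lemma is a version of the
Erd\H{o}s--Kahane argument \cite{Erd40,Kah71} that is uniform over all chains.

\begin{lemma}[Quiet chains]\label{lem:quiet}
If the indices $j,\ldots,j+s$ of a chain are quiet, then $\|y_{j+s}\|\le\rho^s$.
Moreover, there is $\eta\in(0,1/2)$ such that for all large $R$ there is a set
$E_R\subset\R/\Z$ of at most $R^{1/100}$ points with the following property. If a
chain $y_0,\ldots,y_{n(R)}$ has at most $\eta\log R$ loud indices, then
$y_{n(R)}$ is within $1/R$ of $E_R$ modulo one.
\end{lemma}

\begin{proof}
Write $y_j=K_j+\varepsilon_j$ with $K_j\in\Z$ and $|\varepsilon_j|\le1/2$. Then
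\[
 d_j=\varepsilon_{j+1}-\rho_j\varepsilon_j=\rho_jK_j-K_{j+1}
 \in H^{-1}\Z\cap[-1,1].
\]
Thus $d_j=0$ when $j$ and $j+1$ are both quiet, which gives the first claim.

For the second claim, let $n=n(R)$. We have
\[
 \Bigl|\varepsilon_n-\sum_{j<n}d_j\frac{y_n}{y_{j+1}}\Bigr|
 =\frac{y_n}{y_0}|\varepsilon_0|\le\frac1R ,
\]
and we let $E_R$ be the set of possible values of the sum. It has at most
$s=\lfloor2\eta\log R\rfloor$ non-zero terms. Listed in order of decreasing $j$
and padded with zeros, these can be written as
$d'_h[z_1+\cdots+z_h]^{-1}$ for $1\le h\le s$, where
$d'_h\in H^{-1}\Z\cap[-1,1]$ and $(z_1,\ldots,z_s)\in\Z^{2s}$ has $\ell^1$ norm at
most $4Dn$. Hence
\[
 |E_R|\le(2H+1)^s4^s\binom{4Dn+2s}{2s}.
\]
As $n=O(\log R)$, this is at most $R^{1/100}$ if $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
We may assume that $A$ is large. The constants $c,C,c_0,c_1,c_2,C_2$ below
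depend only on $\lambda$, $t$ and $\mathcal P$. Let $w\in\partial Q$ and
$N=\ell(w)$, which is large in both (a) and (b).

\smallskip
\emph{Step 1: a random walk bound.}
Consider the random walk with $u_0=w$ and $u_{j+1}=u_j-v_i-v_{i'}$, where at each
step $i$ and $i'$ are new independent samples from $p^+$. Let
$n=2\lfloor c_1N\rfloor$, with $c_1$ so small that $[u_j]\ge1$ for all $j\le n$.
The numbers $y_j=m\tau[u_j]$ form a chain, and the words loud and quiet refer to
this chain. Put $\theta_j=|\cos(\pi y_j)|$ if the step from $u_j$ to $u_{j+1}$
has $\{i,i'\}=\{1,2\}$, and $\theta_j=1$ otherwise.

When \eqref{eq:functional} is applied twice, the terms indexed by $(1,2)$ and
$(2,1)$ add up to a number of modulus
$2|p_1p_2\cos(\pi\tau\xi)\widehat\nu_p(\lambda_1\lambda_2\xi)|$. We iterate this
$n$ times and then use \eqref{eq:trivial} and $[u_n]\le\lambda_*^{2n}[w]$ to get
\begin{equation}\label{eq:majorant}
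 |\widehat\nu_p(m[w])|
 \le\|p\|_1^{2n}\,\E\Bigl[|\widehat\nu_p(m[u_n])|\prod_{j<n}\theta_j\Bigr]
 \le C(m[w])^{\gamma(p)}\,\E\Bigl[\prod_{j<n}\theta_j\Bigr].
\end{equation}
If $j$ is loud, the conditional expectation of $\theta_j$ given the first $j$
steps is at most $e^{-c_0}$ for some $c_0>0$. So if $I$ is an interval of indices
and $K_I$ is the number of loud indices in $I$, then
\begin{equation}\label{eq:supermartingale}
 \E\Bigl[e^{c_0K_I}\prod_{j\in I}\theta_j\Bigr]\le1 .
\end{equation}
This also holds conditionally on the walk up to the beginning of $I$.

Call $u\in\Z^2$ \emph{remote} if $[u]\ge1$, $|u|\le C_2N$ and some coordinate of
$u$ is at most $-c_2N$. One coordinate of $w$ is at most $D$, and both
coordinates of the walk have negative drift since $p^+$ is resonant. By
Hoeffding's inequality, for suitable $c_2$ and $C_2$,
\begin{equation}\label{eq:remote}
 \Prob(u_j\text{ is remote for all }n/2\le j<n)\ge1-Ce^{-cN}.
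\end{equation}
If $u$ is remote, the denominator of $[u]$ is at least $2^{c_2N}$. So by
Lemma~\ref{lem:ridout}, for every $\varepsilon>0$ and all $N$ that are large in
terms of $\varepsilon$,
\begin{equation}\label{eq:ridout}
 \|q[u]\|\ge q^{-2}e^{-\varepsilon N}
 \qquad\text{for remote $u$ and integers }1\le q<2^{c_2N}.
\end{equation}

\smallskip
\emph{Step 2: proof of \textup{(a)}.}
Call $u\in\Z^2$ \emph{major} if
\begin{equation}\label{eq:dirichlet}
 \Bigl|\tau[u]-\frac rq\Bigr|\le\frac1{qR}
\end{equation}
for some integers $r$ and $1\le q\le R/(4H)$, and \emph{minor} otherwise. If $u$
is minor, Dirichlet's theorem gives coprime $r$ and $q$ that satisfy
\eqref{eq:dirichlet} with $R/(4H)<q\le R$. For $1\le m\le R$ the number
$m\tau[u]$ is then within $1/q$ of $mr/q$. Hence it lies in a given arc of length
$2/R$ for at most $20H$ values of $m$.

Let $\mathcal B_R$ be the set of $m\in\{1,\ldots,R\}$ such that $m\tau[u]$ is
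within $1/R$ of $E_R$ for some minor $u$ with $|u|\le R^{1/5}$. Then
$|\mathcal B_R|\le CR^{2/5+1/100}\le R^{1/2}$.

Let $m\notin\mathcal B_R$ and $C_*\log R\le N\le R^{1/10}$, where $C_*$ is large
enough that $\tau R<2^{c_2N}$. We work on the event in \eqref{eq:remote}. Suppose
that $u_j,\ldots,u_{j+s}$ are major and remote, with approximations
$r_h/q_h$ for $j\le h\le j+s$. For $j\le h<j+s$ we have
\[
 \Bigl|\rho_h\frac{r_h}{q_h}-\frac{r_{h+1}}{q_{h+1}}\Bigr|
 \le\frac{q_h+q_{h+1}}{q_hq_{h+1}R}<\frac1{Hq_hq_{h+1}},
\]
so the left-hand side vanishes. The error in \eqref{eq:dirichlet} is thus
multiplied by $\rho_h\le\rho$ at each step, and
$\|q_{j+s}\tau[u_{j+s}]\|\le\rho^s$. By \eqref{eq:ridout} with
$\varepsilon=1/A$, this forces $s\le C(\log R+N/A)$.

After increasing $C$, every block of $\lceil C(\log R+N/A)\rceil$ consecutive
indices in $[n/2,n)$ therefore contains an index $j$ for which $u_j$ is minor and
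$j-n(R)$ also lies in the block. Since $|u_j|\le C_2N\le R^{1/5}$ and
$m\notin\mathcal B_R$, Lemma~\ref{lem:quiet} shows that the block has at least
$\eta\log R$ loud indices. For $C_*$ and $A$ large, there are at least
$cN/(\log R+N/A)$ disjoint blocks. So the total number of loud indices is at
least $c\min\{N,A\log R\}$. Now (a) follows from \eqref{eq:majorant},
\eqref{eq:supermartingale} and \eqref{eq:remote}.

\smallskip
\emph{Step 3: proof of \textup{(b)}.}
Here $m\le N^{10}$ is arbitrary, and we use the randomness of the walk in place
of the choice of $m$. Fix a positive integer $B$ and let
$L=\lfloor n/(6B)\rfloor$, so that $[n/2,n)$ contains $B$ disjoint blocks of $3L$
indices. Call a block \emph{bad} if all its points $u_j$ are remote and it has at
most $\eta\log L$ loud indices. We claim that if $N$ is large in terms of $B$,
then for each block, conditionally on the walk up to its beginning,
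\begin{equation}\label{eq:bad}
 \Prob(\text{the block is bad})\le L^{-1/4}.
\end{equation}
Granting this, \eqref{eq:supermartingale}, \eqref{eq:remote} and the Markov
property give
\[
 \E\Bigl[\prod_{j<n}\theta_j\Bigr]
 \le\bigl(L^{-1/4}+L^{-c_0\eta}\bigr)^B+Ce^{-cN}.
\]
Then (b) follows from \eqref{eq:majorant} by taking $B$ large in terms of $A$.

To prove \eqref{eq:bad}, relabel the block as $0\le j<3L$ and regard $u_0$ as
fixed. During the block the walk stays in
$\mathcal U=\{u\in\Z^2:|u-u_0|\le6DL\}$. We construct a small deterministic subset
of $\mathcal U$ that every bad block must visit.

Let $\delta=\rho^{L/\log L}$. For remote $u\in\mathcal U$ with
$\|m\tau[u]\|\le\delta$, let $K(u)\ge1$ be the integer nearest to $m\tau[u]$ and
put $\zeta(u)=K(u)/[u]$. If $u$ and $u'$ are two such points and
$[u'-u]=P/P'$ in lowest terms, then
\[
 |P'K(u')-PK(u)|\le(P+P')\delta\le2\cdot6^{|u-u'|}\delta .
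\]
Hence $\zeta(u)=\zeta(u')$ whenever $|u-u'|\le cL/\log L$. The set
$\mathcal V\subset\Z[1/6]$ of values of $\zeta$ thus has $O(\log^2L)$ elements.

Call $u\in\mathcal U$ \emph{special} if for some $\zeta\in\mathcal V$ the fraction
$\zeta[u]=r/q$, written in lowest terms, has $L^2<q\le HL^2$ and lies within
$2L^{-2}$ of $E_{L^2}$ modulo one. Since $q$ has no prime factors other than $2$
and $3$, there are $O(\log^2L)$ choices for $q$, and then $O(L^{1/50})$ choices
for $r$ modulo $q$.

These data and $\zeta$ determine $u$. Indeed, suppose that $\zeta[u']=r'/q$ with
$u'\in\mathcal U$ and $r'\equiv r\pmod q$, so that $[u'-u]=r'/r$. If $6$ divides
$q$, then $r$ and $r'$ are coprime to $6$ and $u'=u$. If $q$ is a power of two,
then $r'/r=3^b$ with $|b|\le12DL$ and $3^{|b|}\equiv1\pmod q$. The order of $3$
modulo $q$ is $q/4>12DL$, so $b=0$. If $q$ is a power of three we argue in the
same way, as the order of $2$ modulo $q$ is $2q/3$. We conclude that there are
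$O(L^{1/50}\log^4L)$ special points.

Now suppose that the block is bad. Then $[L,2L)$ contains more than
$1+L/\log L$ consecutive quiet indices. By Lemma~\ref{lem:quiet}, the last of
these, say $j_0$, satisfies $\|y_{j_0}\|\le\delta$. Let $\zeta=\zeta(u_{j_0})$ and
let $q_j$ be the denominator of $\zeta[u_j]$. Then $q_{j_0}=1$, and for
$j\ge j_0$,
\[
 q_{j+1}\le Hq_j\quad\text{ and }\quad
 |y_j-\zeta[u_j]|\le\delta\rho^{j-j_0}.
\]
If $q_{3L-1}\le L^2$, we would have
$\|q_{3L-1}m\tau[u_{3L-1}]\|\le L^2\rho^L$. This contradicts \eqref{eq:ridout}
when $\varepsilon$ is small in terms of $B$. So there is a first index
$j_1\in(j_0,3L)$ with $q_{j_1}>L^2$, and it satisfies $q_{j_1}\le HL^2$. By
Lemma~\ref{lem:quiet} with $L^2$ in place of $R$, the number $y_{j_1}$ is within
$L^{-2}$ of $E_{L^2}$. Therefore $u_{j_1}$ is special.

It remains to bound the probability of visiting a given point $u$ at some time
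$j\in[L,3L)$. By (i), the walk is genuinely two-dimensional after
symmetrization, so Fourier inversion gives the standard bound
$\Prob(u_j=u)\le C/L$, uniformly for $p\in\mathcal P$. By Hoeffding's inequality,
$\Prob(u_j=u)\le2\exp(-cL^{1/5})$ unless
$|\ell(u_0-u)-2\chi j|\le L^{3/5}$, and the latter holds for $O(L^{3/5})$ values
of $j$. The probability of such a visit is therefore $O(L^{-2/5})$. Summing over
the special points, the block is bad with probability
$O(L^{1/50-2/5}\log^4L)$. This proves \eqref{eq:bad} and completes the proof.
\end{proof}

\end{document}
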